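\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{examples}[theorem]{Examples}

\newcommand{\BB}{\mathbb B}
\newcommand{\BC}{\mathbb C}
\newcommand{\BR}{\mathbb R}
\newcommand{\BS}{\mathbb S}
\newcommand{\BT}{\mathbb T}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\MinVol}{MinVol}
\DeclareMathOperator{\Ad}{Ad}

\title{The Minimal Volume of Complex Projective Spaces\\ and Flag Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It is shown that the Fubini--Study metric does not realize the minimal volume
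of $\CP^n$ if $n\geq5$ is odd. There are metrics with sectional curvature in
$[-1,1]$ whose volume is $O(n^{5/2}4^{-n})$ times the Fubini--Study volume.
The same holds with any K\"ahler metric on a flag manifold of odd complex
dimension in place of the Fubini--Study metric. Both facts are derived from
an explicit estimate for manifolds carrying a circle action whose fixed
points cancel in pairs.
\end{abstract}

\section{Introduction}\label{sec-I}

We call a Riemannian metric \emph{admissible} if its sectional curvature $K$
satisfies $|K|\leq1$. The \emph{minimal volume} of a closed manifold $M$,
introduced by M.~Gromov~\cite{Gro82}, is
\[
\MinVol(M):=\inf\bigl\{\,\vol(M,g)\ ;\ g\text{ is admissible}\,\bigr\}.
\]
A basic problem about this invariant is to find out which metrics realize it
(cf.\ M.~Berger \cite[Chapter~11, in particular Question~266]{Ber03}). For
surfaces with nonzero Euler characteristic the metrics of constant curvature
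$\pm1$ do so, by the Gauss--Bonnet theorem. For closed hyperbolic manifolds
the hyperbolic metric does so, by a theorem of G.~Besson, G.~Courtois, and
S.~Gallot~\cite{BCG95}.

This paper is concerned with the corresponding problem in positive curvature.
An even-dimensional compact symmetric space of rank one has positive Euler
characteristic, hence positive minimal volume. The symmetric metric, scaled
so that $\max K=1$, is the natural candidate for a minimizer. To our
knowledge it has not been decided for any of these spaces of dimension
greater than two whether it is one. We decide this question, in the negative,
for the complex projective spaces $\CP^n$ with $n\geq5$ odd.

We write $\sigma_k$ for the volume of the unit sphere $\BS^k$. The
Fubini--Study metric $g_{FS}$ is normalized by $\max K=1$. Its volume is
\[
v_n:=\vol(\CP^n,g_{FS})=(4\pi)^n/n!\,.
\]
We also put
\begin{equation}\label{I.q}
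\Lambda:=\pi(1+\sqrt2),\qquad
q_n:=\frac{1+\sqrt2}{2}\;n(n+1)\binom{2n-2}{n-1}^{-1}.
\end{equation}

\begin{theorem}\label{thm-I.P}
Let $n\geq3$ be odd. Then
\[
\MinVol(\CP^n)\leq\Lambda(n+1)\sigma_{2n-2}=q_nv_n .
\]
If $n\geq5$, then $q_n<1$, so that $g_{FS}$ does not realize the minimal
volume. Moreover, $q_n=O(n^{5/2}4^{-n})$ as $n\to\infty$.
\end{theorem}
\begin{proof}
Section~\ref{sec-S}.
\end{proof}

For instance, $q_5<0.52$, $q_7<0.074$, and $q_9<0.0085$. We know of no
earlier upper bound for $\MinVol(\CP^n)$ that is smaller than $v_n$.

The only property of $\CP^n$ which enters the proof is the presence of a
circle action of a special kind. Let $M$ be a closed connected oriented
manifold of even dimension. A smooth circle action on $M$ is said to be
\emph{balanced} if it has finitely many fixed points and these can be grouped
into disjoint pairs $\{p,p'\}$ such that, for each pair, there is an
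equivariant linear isomorphism $T_pM\to T_{p'}M$ which reverses the
orientation. By a \emph{flag manifold} we mean a quotient $G^\BC/P$ of a
complex semisimple Lie group by a parabolic subgroup.

\begin{examples}\label{exa-I}
(a) A circle action with finitely many fixed points is balanced if it
commutes with an orientation reversing diffeomorphism.

(b) Every even-dimensional sphere has a balanced action.

(c) If $n$ is odd, then $\CP^n$ has a balanced action.

(d) More generally, every flag manifold of odd complex dimension has a
balanced action.

(e) If $M$ has a balanced action and the closed connected oriented
even-dimensional manifold $M'$ has a circle action with finitely many fixed
points, then the diagonal action on $M\times M'$ is balanced.
\end{examples}
\begin{proof}[Proofs]
Section~\ref{sec-B}.
\end{proof}

The following estimate is the main result of this paper.

\begin{theorem}\label{thm-I.B}
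Suppose $M$ has dimension $m\geq4$ and carries a balanced circle action. Then
\begin{equation}\label{I.B}
\MinVol(M)\leq\Lambda\,\chi(M)\,\sigma_{m-2}.
\end{equation}
\end{theorem}
\begin{proof}
Section~\ref{sec-S}.
\end{proof}

The bound does not depend on the weights of the action at its fixed points.
Its right-hand side equals $(1+\sqrt2)(m-1)\cdot\chi(M)\sigma_m/2$. Here
$|\chi|\sigma_m/2$ is the volume of a closed manifold of constant curvature
$\pm1$ and Euler characteristic $\chi$. Thus \eqref{I.B} exceeds the constant
curvature value only by a factor which is linear in the dimension. The
Fubini--Study volume exceeds it by an exponential factor, and so does the
volume of every admissible K\"ahler metric on a flag manifold. This leads to
the following extension of Theorem~\ref{thm-I.P}.

\begin{theorem}\label{thm-I.K}
Let $M$ be a flag manifold of odd complex dimension $n\geq3$, and let $g$ be
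a K\"ahler metric on $M$ with $K\leq1$. Then
\[
\MinVol(M)\leq q_n\vol(M,g).
\]
In particular, no K\"ahler metric realizes $\MinVol(M)$ if $n\geq5$.
\end{theorem}
\begin{proof}
Section~\ref{sec-S}.
\end{proof}

This applies to all Hermitian symmetric spaces of compact type and odd
complex dimension at least five. Among them are the quadrics of these
dimensions, the Grassmannians of $a$-planes in $\BC^{a+b}$ with $ab\geq5$
odd, and the products $\CP^1\times\CP^{2k}$ with $k\geq2$. For products with
many factors the gain is more than exponential.

\begin{corollary}\label{cor-I}
If $M$ carries a balanced action, then $\MinVol(M^r)^{1/r}\to0$ as
$r\to\infty$.
\end{corollary}

For $M=\BS^2$ this should be compared with $\MinVol(\BS^2)=4\pi$.

We obtain Theorem~\ref{thm-I.B} in two steps. First, the two fixed points of
each pair are removed by joining them through an invariant tube. This
produces a manifold $N$ with a circle action without fixed points. Second,
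$M$ is recovered from $N$ by surgery along loops which run through the tubes.
The next theorem bounds the volume needed for the second step.

\begin{theorem}\label{thm-I.S}
Let $N$ be a closed connected oriented manifold of dimension $m\geq4$ which
carries a circle action without fixed points. Suppose $M$ is obtained from
$N$ by surgery along $k$ disjoint framed circles. Then
\[
\MinVol(M)\leq2k\Lambda\sigma_{m-2}.
\]
\end{theorem}
\begin{proof}
Section~\ref{sec-S}.
\end{proof}

No relation between the circles and the action is required. In the metrics
which we construct, all but an arbitrarily small amount of the volume lies in
$k$ Riemannian products of a disk with the unit sphere $\BS^{m-2}$. The rest
of $M$ is collapsed along circles.

Several ingredients of the construction are known. Shrinking the orbits of a
circle action without fixed points, and passing from one collapsed circle to
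another one which commutes with it, are due to M.~Gromov~\cite{Gro82} and to
J.~Cheeger and M.~Gromov~\cite{CG86}. The metric on our disks approximates
Gromov's complete metric of area $2\Lambda$ on $\BR^2$, which was shown by
C.~Bavard and P.~Pansu~\cite{BP86} to have the least possible area.
G.P.~Paternain and J.~Petean \cite[Theorem~5.14]{PP03} proved that
$\mathcal T$-structures persist under surgery along spheres which are
completely transversal to the orbits, and that polarized ones persist if the
dimension and the codimension are odd. The decomposition used in the proof of
Theorem~\ref{thm-I.S} is a variant of theirs. Equivariant self-connected sums
at oppositely oriented fixed points were used by D.~Kotschick
\cite[Section~5]{Kot12} to show that
$k(\BS^2\times\BS^2)\,\#\,(k+1)(\BS^1\times\BS^3)$ has zero minimal volume.
What we add is that these self-connected sums can be undone with an explicit
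amount of volume, and that this amount is far below the volume of the
symmetric metrics.

Results on the minimality of model metrics within restricted classes of
metrics are found in M.~Ville~\cite{Vil87} and in~\cite{BCG91}.
A.~Song~\cite{Son21} has introduced the essential minimal volume and has
bounded it, for Einstein four-manifolds, by a constant multiple of the Euler
characteristic. Since his invariant does not exceed $\MinVol$, all our
estimates apply to it as well.

Our results do not settle all spaces of rank one. Since $q_3=1+\sqrt2$, we
obtain no improvement for $\CP^3$, and \eqref{I.B} gives none for spheres
(for $\BS^4$ see the questions in~\cite{Son21}). Furthermore, a manifold with
a balanced action is oriented cobordant to one with zero minimal volume, so
its Pontryagin numbers vanish. Hence the method does not apply to $\CP^n$
with $n$ even, to the quaternionic projective spaces of dimension at least
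eight, or to the Cayley plane. These cases remain open.

Section~\ref{sec-N} fixes the notation. Section~\ref{sec-P} contains
curvature estimates and a general position argument which puts framed circles
into a normal form with respect to a circle action. In Section~\ref{sec-C} we
construct two families of functions of one variable. They are used in
Section~\ref{sec-M} to define three model pieces. Section~\ref{sec-B} treats
the examples and gives a lower bound for the volume of K\"ahler metrics. The
theorems stated above are proved in the last section.

\section{Notations and Definitions}\label{sec-N}

Manifolds, maps, actions, and metrics are smooth. We denote by $\BB^k$ the
closed unit ball of $\BR^k$, by $\mathring\BB^k$ its interior, and by $g_k$
the round metric of the unit sphere $\BS^k$. The group $\BT:=\BR/2\pi\BZ$ is
identified with $\BS^1$, and its elements are written $\alpha$ or $\beta$. We
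recall that
\begin{equation}\label{N.s}
\sigma_{2n}=\frac{2\,(4\pi)^n\,n!}{(2n)!},\qquad
\sigma_{m-2}=\frac{m-1}{2\pi}\,\sigma_m .
\end{equation}

Let $X$ be a compact manifold with boundary and $h$ a metric on $\partial X$.
A metric on $X$ is \emph{cylindrical with boundary value} $h$ if it equals
$dt^2+h$ in some collar $[0,\tau)\times\partial X$. If boundary components of
manifolds with cylindrical metrics are identified by isometries, then these
collars define a smooth structure on the union for which the metrics combine
to a smooth metric. The diffeomorphism type of the union depends only on the
identifying maps. It does not change if a cylinder over a common boundary is
inserted between two pieces.

Let $N$ be a closed $m$-dimensional manifold. A \emph{framed circle} in $N$
is an embedding $\psi\colon\BT\times\BB^{m-1}\to N$, and $\psi(\cdot,0)$ is
its \emph{core}. \emph{Surgery} along disjoint framed circles
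$\psi_1,\dots,\psi_k$ removes the sets $\psi_j(\BT\times\mathring\BB^{m-1})$
and attaches $k$ copies of $\BB^2\times\BS^{m-2}$ by means of the maps
$\psi_j|\BT\times\BS^{m-2}$. The diffeomorphism type of the result depends
only on the isotopy class of the family $(\psi_j)$. For these facts, the
uniqueness of tubular neighborhoods, and the disk theorem we refer
to~\cite{Kos93}.

A \emph{circle action} is an action of $\BT$, written
$(\alpha,p)\mapsto\alpha\cdot p$. A \emph{fixed point} is a point which is
fixed by all of $\BT$. Thus an action has no fixed points if and only if its
generating vector field has no zeros. We use the following standard facts
(see~\cite{Bre72}). A circle action on a compact manifold has only finitely
many isotropy groups. The components of the fixed point set of a closed
subgroup are closed submanifolds. The set of points with trivial isotropy is
open and is a principal $\BT$-bundle over its orbit space.

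\section{Preliminaries}\label{sec-P}

If $g$ is a metric and $L>0$, then the sectional curvatures of $L^2g$ are
those of $g$ divided by $L^2$. We need two further elementary curvature
estimates.

\begin{lemma}\label{lem-P.K}
{\rm(i)} A Riemannian product of admissible metrics is admissible.

{\rm(ii)} Let $R$ be a positive function on an interval $J$ with
$|\ddot R|\leq R$. If $k\geq2$, assume in addition that $R\geq1$ and
$|\dot R|\leq R$. Then $dt^2+R^2g_k$ is an admissible metric on
$J\times\BS^k$.
\end{lemma}
\begin{proof}
(1) Let $u=(u_1,u_2)$ and $v=(v_1,v_2)$ be orthonormal tangent vectors of a
product. The curvature of the plane which they span equals
\[
K_1\,|u_1\wedge v_1|^2+K_2\,|u_2\wedge v_2|^2,
\]
where $K_i$ is a sectional curvature of the $i$-th factor (the $i$-th term is
absent if $u_i\wedge v_i=0$). Since
$|u_1\wedge v_1|^2+|u_2\wedge v_2|^2\leq|u\wedge v|^2=1$, we get~(i).

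(2) The curvature operator of $dt^2+R^2g_k$ has the eigenvalue $-\ddot R/R$
and, if $k\geq2$, the eigenvalue $R^{-2}-(\dot R/R)^2$, and no others. Both
lie in $[-1,1]$. This proves~(ii).
\end{proof}

The next lemma is well known \cite{Gro82,CG86}. We include its short proof.

\begin{lemma}\label{lem-P.C}
Let $X$ be a compact manifold, possibly with boundary, which carries a circle
action without fixed points. Let $\xi$ be the generating vector field and $g$
an invariant metric. For $0<\ve\leq1$ set
\[
g^\ve:=g-(1-\ve^2)\,|\xi|^{-2}\,g(\xi,\cdot)^2 .
\]
Then $\vol(X,g^\ve)=\ve\vol(X,g)$, and the sectional curvatures of $g^\ve$
are bounded uniformly with respect to $\ve$.
\end{lemma}
\begin{proof}
The metric $g^\ve$ arises from $g$ by multiplying the length of $\xi$ by
$\ve$ and leaving $\xi^\perp$ unchanged. This gives the volume formula.

The field $\xi$ has no zeros and is tangent to $\partial X$. Hence each point
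has a neighborhood with coordinates $(s,x)$ in which $\xi=\partial_s$. By the
invariance of $g$,
\[
g=h+\varphi^2(ds+A)^2 ,
\]
where the metric $h$, the positive function $\varphi$, and the one-form $A$
are defined on the domain of the variable $x$. With $s':=\ve s$ we find
\[
g^\ve=h+\varphi^2(ds'+\ve A)^2 .
\]
The coefficients of the right-hand side are independent of $s'$, are smooth
in $(x,\ve)$ for $0\leq\ve\leq1$, and form a positive definite matrix for all
these values, including $\ve=0$. So the sectional curvatures are bounded for
$0\leq\ve\leq1$ if $x$ stays in a compact set. Now the claim follows from the
compactness of $X$.
\end{proof}

For $m\geq4$ we define an embedding
\begin{equation}\label{P.i}
\iota\colon\BB^{m-1}\to\BT\times\mathring\BB^{m-2},\qquad
y=(y_1,y')\mapsto(y_1,\,y'/2),
\end{equation}
where $y_1\in[-1,1]$ is read modulo $2\pi$. The following lemma shows that
any family of framed circles can be placed in regions where the given action
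is part of a free action of $\BT^2$.

\begin{lemma}\label{lem-P.G}
Let $N$ be a closed connected oriented manifold of dimension $m\geq4$ with an
effective circle action without fixed points. Every family of $k$ disjoint
framed circles in $N$ is isotopic to a family $(\psi_j)$ with the following
property. There are embeddings
\[
\Psi_j\colon\BT\times\BT\times2\BB^{m-2}\to N,\qquad1\leq j\leq k,
\]
with disjoint images such that
\begin{equation}\label{P.G}
\alpha'\cdot\Psi_j(\alpha,\beta,x)=\Psi_j(\alpha+\alpha',\beta,x),\qquad
\psi_j(\beta,y)=\Psi_j(y_1,\beta,y'/2).
\end{equation}
\end{lemma}
\begin{proof}
(1) Fix an invariant metric. An element $\alpha\neq0$ of $\BT$ acts as an
orientation preserving isometry which is not the identity. Since $N$ is
connected, its differential at a point which it fixes is not the identity.
Being orientation preserving, this differential is not a reflection in a
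hyperplane either. Hence each component of the fixed point set of $\alpha$
has codimension at least two. The isotropy groups are finite, and there are
only finitely many of them. So the complement of the set $N^*$ of points with
trivial isotropy is a finite union of submanifolds of codimension at least
two. By transversality, we can assume after an isotopy that the cores
$\gamma_j$ of the given framed circles lie in $N^*$.

(2) Let $\varpi\colon N^*\to Q$ be the projection onto the orbit space. It is
a principal $\BT$-bundle over an orientable manifold of dimension
$m-1\geq3$. Maps from a closed one-dimensional manifold into $Q$ can thus be
approximated by embeddings. Consequently, an arbitrarily $C^1$-small homotopy
moves the curves $\varpi\circ\gamma_j$ to disjoint embedded circles. We lift
this homotopy horizontally with respect to a connection, starting at the
curves $\gamma_j$. The lift is $C^1$-small too, hence an isotopy, and it
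extends to an isotopy of $N$. So we can assume that the curves
$\varpi\circ\gamma_j$ are disjoint embeddings.

(3) Since $Q$ is orientable, these circles have trivial normal bundles. We
choose disjoint tubular neighborhoods
$e_j\colon\BT\times2\BB^{m-2}\to Q$ with $e_j(\cdot,0)=\varpi\circ\gamma_j$.
The curve $\gamma_j$ is a lift of $e_j(\cdot,0)$. By parallel transport along
the rays of $2\BB^{m-2}$ it extends to a lift $\tilde e_j$ of $e_j$. Then
\[
\Psi_j(\alpha,\beta,x):=\alpha\cdot\tilde e_j(\beta,x)
\]
defines disjoint embeddings satisfying the first equation in \eqref{P.G}.
Furthermore, $\tilde\psi_j(\beta,y):=\Psi_j(y_1,\beta,y'/2)$ is a framed
circle with core $\gamma_j$.

(4) By the uniqueness of tubular neighborhoods, the given family is isotopic
to the family
\[
(\beta,y)\mapsto\tilde\psi_j\bigl(\beta,A_j(\beta)y\bigr)
\]
for suitable loops $A_j\colon\BT\to O(m-1)$. Homotopic loops give isotopic
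families. As $m-2\geq2$, each loop in $O(m-1)$ is freely homotopic to a loop
in the subgroup $O(m-2)$ which acts on $y'$ alone. Thus we can assume that
$A_j$ takes its values in this subgroup. We replace $\Psi_j(\alpha,\beta,x)$
by $\Psi_j\bigl(\alpha,\beta,A_j(\beta)x\bigr)$. Then both equations in
\eqref{P.G} hold.
\end{proof}

\section{Profiles}\label{sec-C}

The first family of functions serves to change the radius of a circle or of a
sphere.

\begin{lemma}\label{lem-C.T}
There is a constant $c$ with the following property. Given $a,b>0$, set
$T:=c\bigl(1+|\log(b/a)|\bigr)$. Then there exists a smooth monotone function
$R$ on $[0,T]$ which equals $a$ near $0$, equals $b$ near $T$, and satisfies
$|\dot R|\leq R$ and $|\ddot R|\leq R$.
\end{lemma}
\begin{proof}
Fix a smooth increasing function $\eta$ on $[0,1]$ which equals $0$ near $0$
and $1$ near $1$. Put $c:=2\max\{1,\|\dot\eta\|_\infty,\|\ddot\eta\|_\infty\}$,
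$\lambda:=\log(b/a)$, and
\[
R(t):=a\exp\bigl(\lambda\eta(t/T)\bigr).
\]
Then $|\dot R/R|\leq|\lambda|\,\|\dot\eta\|_\infty/T\leq1/2$ and
\[
|\ddot R/R|\leq|\lambda|\,\|\ddot\eta\|_\infty/T^2+(\dot R/R)^2\leq1/2.
\qedhere
\]
\end{proof}

We call $R$ a \emph{transition from $a$ to $b$}. The second family describes
disks which end in a thin cylinder and whose area is close to $2\Lambda$.

\begin{lemma}\label{lem-C.D}
Suppose $0<\delta\leq1/2$. There exist $\ell>1$ and a smooth function $f$ on
$[0,\ell]$ such that
\begin{enumerate}
\item[{\rm(i)}] $f(r)=\sin r$ for $0\leq r\leq1$, and $f=\delta$ near $\ell$;
\item[{\rm(ii)}] $f>0$ and $|\ddot f|\leq f$ on $(0,\ell]$;
\item[{\rm(iii)}]
$\displaystyle\int_0^\ell f\,dr\leq\frac{1+\sqrt2+3\delta^2}{\cos\delta}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\phi$ be a smooth, even, nonnegative function with support in
$(-\delta,\delta)$ and integral $1$. We set
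\[
\kappa:=\int\phi(s)\cos s\,ds\in[\cos\delta,1],\qquad d:=\kappa\delta .
\]
Since $\phi$ is even, $\phi*\sin=\kappa\sin$. We define
$r_0\in(\pi/2,3\pi/4)$ and $r_1>r_0$ by
\[
-\cos r_0=d\sinh(r_1-r_0)=\sqrt{(1-d^2)/2}.
\]
Then $\sin r_0=d\cosh(r_1-r_0)=\sqrt{(1+d^2)/2}$. Hence
\[
F(r):=\begin{cases}
\sin r, & r\leq r_0,\\
d\cosh(r_1-r), & r_0\leq r\leq r_1,\\
d, & r\geq r_1,
\end{cases}
\]
defines a piecewise smooth $C^1$ function on $\BR$. On $(0,\infty)$ it is
positive and satisfies $|\ddot F|\leq F$ almost everywhere. Moreover,
\begin{equation}\label{C.F}
\int_0^{r_1}F\,dr=1-\cos r_0+d\sinh(r_1-r_0)\leq1+\sqrt2 .
\end{equation}

(2) We put $f:=\kappa^{-1}\phi*F$ and $\ell:=r_1+2\delta$. Then $f(r)=\sin r$
for $r\leq r_0-\delta$, and $r_0-\delta>1$. For $r\geq r_1+\delta$ we have
$f(r)=d/\kappa=\delta$. This shows~(i), and also (ii) on $(0,1]$. If
$r\geq\delta$, then the convolution involves only values of $F$ on
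$(0,\infty)$. Hence $f(r)>0$ and
\[
|\ddot f(r)|\leq\kappa^{-1}\bigl(\phi*|\ddot F|\bigr)(r)\leq f(r).
\]
Thus (ii) is true.

(3) Since $F\leq0$ on $[-\delta,0]$ and $F\geq0$ on $[0,\infty)$,
\[
\int_0^\ell f\,dr
=\kappa^{-1}\int\phi(s)\int_{-s}^{\ell-s}F(r)\,dr\,ds
\leq\kappa^{-1}\int_0^{r_1+3\delta}F\,dr .
\]
Now (iii) follows from \eqref{C.F}, $d\leq\delta$, and $\kappa\geq\cos\delta$.
\end{proof}

\section{Model Caps, Funnels, and Necks}\label{sec-M}

In this section $m\geq4$. We describe three $m$-dimensional pieces. Only the
first one, the \emph{cap}, contributes to the volume in the limit.

\begin{proposition}\label{pro-M.C}
For $0<\delta\leq1/2$ there is an admissible cylindrical metric on
$\BB^2\times\BS^{m-2}$ whose boundary value is $\delta^2d\beta^2+g_{m-2}$ and
whose volume $V(\delta)$ satisfies
\[
\limsup_{\delta\to0}V(\delta)\leq2\Lambda\sigma_{m-2}.
\]
\end{proposition}
\begin{proof}
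Let $f$ and $\ell$ be as in Lemma~\ref{lem-C.D}. We write the points of
$\BB^2$ as $(r/\ell)e^{i\beta}$ with $0\leq r\leq\ell$. The metric
$dr^2+f^2d\beta^2$ is smooth at the center, where it is that of the unit
sphere. It is admissible by Lemma~\ref{lem-P.K}(ii) and has area
$2\pi\int_0^\ell f\,dr$. Its product with $g_{m-2}$ has the stated
properties, due to Lemmas \ref{lem-P.K}(i) and~\ref{lem-C.D}.
\end{proof}

The \emph{funnel} enlarges the sphere while the circle stays short.

\begin{proposition}\label{pro-M.F}
Let $L\geq1$ and $\delta>0$. There is an admissible cylindrical metric on a
compact cylinder over $\BT\times\BS^{m-2}$ whose boundary values at the two
ends are
\[
\delta^2d\beta^2+g_{m-2}\quad\text{and}\quad\delta^2d\beta^2+L^2g_{m-2},
\]
and whose volume is at most $c(m,L)\,\delta$.
\end{proposition}
\begin{proof}
Let $R$ be a transition from $1$ to $L$, defined on $[0,T]$. Then
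$1\leq R\leq L$. By Lemma~\ref{lem-P.K} the metric
$dt^2+R^2g_{m-2}+\delta^2d\beta^2$ is admissible. Its volume is at most
$2\pi\delta\,TL^{m-2}\sigma_{m-2}$, and $T$ depends on $L$ only.
\end{proof}

The \emph{neck} exchanges the roles of two circles. At each point of it at
least one of them is short.

\begin{proposition}\label{pro-M.N}
Let $0<\ve\leq1$. There is an admissible cylindrical metric on a compact
cylinder over $\BT\times\BT\times\BS^{m-3}$ whose boundary values at the two
ends are
\[
\ve^2d\alpha^2+d\beta^2+g_{m-3}\quad\text{and}\quad
d\alpha^2+\ve^2d\beta^2+g_{m-3},
\]
and whose volume is at most $c(m)\,\ve\bigl(1+|\log\ve|\bigr)$.
\end{proposition}
\begin{proof}
Let $R$ be a transition from $\ve$ to $1$, defined on $[0,T]$. We extend it
by $R(t):=\ve$ for $t\leq0$ and consider the metric
\[
dt^2+R(t)^2d\alpha^2+R(-t)^2d\beta^2+g_{m-3},\qquad -T\leq t\leq T.
\]
It is cylindrical with the required boundary values. For $t\geq0$ it is the
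product of $dt^2+R(t)^2d\alpha^2$, a circle of radius $\ve$, and the unit
sphere. The same is true for $t\leq0$ with $\alpha$ and $\beta$ interchanged
and $t$ replaced by $-t$. Hence it is admissible by Lemma~\ref{lem-P.K}.
Since $R(t)R(-t)\leq\ve$, its volume is at most
$2T(2\pi)^2\sigma_{m-3}\,\ve$. As $T=c\bigl(1+|\log\ve|\bigr)$, the claim
follows.
\end{proof}

\section{Balanced Actions and K\"ahler Metrics}\label{sec-B}

\begin{proof}[\bf Proof of Examples~\ref{exa-I}]
(a) Let $p$ be a fixed point. Since it is isolated, $T_pM$ is a direct sum of
complex vector spaces $E_w$, $w=1,2,\dots$, such that $\alpha$ acts on $E_w$
as multiplication by $e^{iw\alpha}$. An equivariant automorphism of $T_pM$
preserves each $E_w$ and is complex linear on it. So it preserves the
orientation.

Call two fixed points equivalent if there is an orientation preserving
equivariant isomorphism between their tangent spaces. Let $\theta$ be an
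orientation reversing diffeomorphism which commutes with the action. It
permutes the fixed points and the equivalence classes, and $\theta^2$ maps
each class onto itself. If $\theta(p)$ were equivalent to $p$, then $T_pM$
would have an orientation reversing equivariant automorphism, which is
impossible. Hence the classes occur in pairs $\{C,\theta(C)\}$ with
$C\neq\theta(C)$. We select one class $C$ from each of these pairs and match
$p\in C$ with $\theta(p)$. The differential of $\theta$ at $p$ is the
required isomorphism.

(b) Let $\BT$ act on $\BS^{2n}\subset\BC^n\times\BR$ by
$\alpha\cdot(z,t)=(e^{i\alpha}z,t)$. There are two fixed points, and (a)
applies with $\theta(z,t):=(z,-t)$.

(c) We set
\[
\alpha\cdot[z_0:z_1:\dots:z_n]:=[z_0:e^{i\alpha}z_1:\dots:e^{in\alpha}z_n],
\qquad
\theta[z_0:\dots:z_n]:=[\bar z_n:\dots:\bar z_0].
\]
The fixed points are the $n+1$ coordinate points. The $j$-th coordinate of
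$\theta(\alpha\cdot z)$ is
$e^{-in\alpha}e^{ij\alpha}\bar z_{n-j}$, so $\theta$ commutes with the
action. Being antiholomorphic, $\theta$ multiplies the orientation by
$(-1)^n=-1$. Thus (a) applies.

(d) A flag manifold $M$ of complex dimension $n$ is diffeomorphic to an
adjoint orbit $\Ad(G)\lambda\subset\mathfrak g$ of a compact connected
semisimple group $G$, where $\lambda$ lies in the Lie algebra $\mathfrak t$
of a maximal torus. Let $W$ be the Weyl group and $w_0$ its longest element.
Let $\xi\in\mathfrak t$ be the sum of the positive coroots, normalized so
that $\exp(2\pi\xi)=1$. It is regular, and $w_0\xi=-\xi$. We let $\alpha$ act
as $\Ad(\exp\alpha\xi)$. By the regularity of $\xi$ the fixed point set is
$M\cap\mathfrak t=W\lambda$, which is finite.

The Chevalley involution is an automorphism of $\mathfrak g$ which equals
$-1$ on $\mathfrak t$. Let $\tau$ be its composition with an inner
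automorphism which induces $w_0$ on $\mathfrak t$, and put $\theta:=-\tau$.
Since $\tau$ is an automorphism with $\tau\xi=\xi$, the map $\theta$ sends
adjoint orbits to adjoint orbits and commutes with $\Ad(\exp\alpha\xi)$.
From $\theta\lambda=w_0\lambda$ we get $\theta(M)=M$. The orbit carries the
symplectic form
\[
\omega_\mu\bigl([u,\mu],[v,\mu]\bigr):=\bigl\langle\mu,[u,v]\bigr\rangle,
\qquad\mu\in M,\quad u,v\in\mathfrak g,
\]
where $\langle\cdot,\cdot\rangle$ is the Killing form. Since
$\theta[u,\mu]=[\tau u,\theta\mu]$ and $\tau$ preserves the Killing form,
$\theta^*\omega=-\omega$. Hence $\theta^*\omega^n=-\omega^n$ for odd $n$, and
(a) applies once more.

(e) The fixed points of the diagonal action are the points $(p,z)$ with $p$
and $z$ fixed. If $p$ is matched with $p'$ by means of
$A\colon T_pM\to T_{p'}M$, then we match $(p,z)$ with $(p',z)$ by means of
$A\oplus\mathrm{id}$.
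\end{proof}

To estimate K\"ahler volumes we recall some classical facts about a flag
manifold $M=G^\BC/P$ of complex dimension $n$ (see \cite{Akh95,BH58}). Let
$W_P\subset W$ be the Weyl group of $P$. Then $\chi(M)=|W/W_P|$. There are
globally generated line bundles $E_1,\dots,E_r$, associated with fundamental
weights, whose Chern classes $x_1,\dots,x_r$ form a basis of $H^2(M,\BR)$.
The one-dimensional Schubert varieties $C_1,\dots,C_r$ are smooth rational
curves with $\int_{C_j}x_i=\delta_{ij}$. The bundle
$E:=E_1\otimes\dots\otimes E_r$ is very ample, and $H^0(M,E)^*$ is an
irreducible representation whose highest weight has stabilizer $W_P$ in $W$.

\begin{lemma}\label{lem-B.K}
Let $g$ be a K\"ahler metric with $K\leq1$ on a flag manifold $M$ of complex
dimension $n$. Then
\[
\vol(M,g)\geq\frac{\chi(M)}{n+1}\,v_n .
\]
\end{lemma}
\begin{proof}
(1) Let $\omega$ be the K\"ahler form, and write $[\omega]=\sum a_ix_i$. Then
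$a_i$ is the area of $C_i$. A complex curve in a K\"ahler manifold is
minimal. So the Gauss equation shows that $C_i$ has Gaussian curvature at
most $1$. By the Gauss--Bonnet theorem, $a_i\geq4\pi$. Since the bundles
$E_i$ are globally generated, every monomial of degree $n$ in the $x_i$ has a
nonnegative integral over $M$. Therefore
\begin{equation}\label{B.d}
\vol(M,g)=\frac1{n!}\int_M\omega^n\geq v_nD,\qquad
D:=\int_M(x_1+\dots+x_r)^n .
\end{equation}

(2) Put $h:=\dim H^0(M,E)$. The number $D\geq1$ is the degree of the image of
$M$ in $\CP^{h-1}$. This image lies in no hyperplane. The degree of an
irreducible projective variety with this property exceeds its codimension
(see~\cite{EH87}). Thus $D\geq h-n$. The $W$-orbit of the highest weight
consists of $|W/W_P|$ distinct weights, so $h\geq\chi(M)$. It follows that
\[
\chi(M)\leq D+n\leq(n+1)D .
\]
Together with \eqref{B.d} this proves the lemma.
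\end{proof}

\section{Surgery and Fixed Points}\label{sec-S}

We now assemble the model pieces.

\begin{proof}[\bf Proof of Theorem~\ref{thm-I.S}]
(1) The kernel of the action is finite. Dividing $\BT$ by it, we can assume
that the action is effective. By Lemma~\ref{lem-P.G} we can also assume that
the framed circles $\psi_j$ satisfy \eqref{P.G}. With $\iota$ from
\eqref{P.i} we set
\[
X:=N\setminus\bigcup_{j=1}^k\Psi_j(\BT\times\BT\times\mathring\BB^{m-2}),
\qquad
Y:=(\BT\times\BB^{m-2})\setminus\iota(\mathring\BB^{m-1}).
\]
Then $X$ is a compact invariant submanifold of $N$, and $\partial X$ consists
of $k$ copies of $\BT\times\BT\times\BS^{m-3}$ with coordinates
$(\alpha,\beta,x)$. The manifold $Y$ has dimension $m-1$, and its points are
written $(\alpha,x)$. Its boundary has the two components
\[
\partial_0Y=\BT\times\BS^{m-3},\qquad\partial_1Y=\iota(\BS^{m-2}).
\]
We identify the second one with $\BS^{m-2}$ by means of $\iota$.

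By \eqref{P.G}, the part of $\Psi_j(\BT\times\BT\times\BB^{m-2})$ which
remains after removing $\psi_j(\BT\times\mathring\BB^{m-1})$ is a copy of
$Y\times\BT$, where $\beta$ is the coordinate of the last factor. Hence $M$
is the union of $X$, of $k$ copies of $Y\times\BT$, and of $k$ copies of
$\BB^2\times\BS^{m-2}$. The $j$-th copy of $Y\times\BT$ is attached to $X$
along $\partial_0Y\times\BT$, and to the $j$-th copy of
$\BB^2\times\BS^{m-2}$ along $\partial_1Y\times\BT$. In the coordinates just
introduced all attaching maps are the identity.

(2) We choose a metric on $X$ which equals
\[
dt^2+d\alpha^2+d\beta^2+g_{m-3},\qquad t:=|x|-1,
\]
on the collars $\Psi_j\bigl(\BT\times\BT\times\{1\leq|x|<3/2\}\bigr)$. There
the action is translation in $\alpha$. So averaging over $\BT$ gives an
invariant metric $g_X$ which has the same form on these collars. The metric
$g_X^\ve$ of Lemma~\ref{lem-P.C} is cylindrical with boundary value
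$\ve^2d\alpha^2+d\beta^2+g_{m-3}$.

We also choose a cylindrical metric $g_Y$ on $Y$ with boundary values
$d\alpha^2+g_{m-3}$ on $\partial_0Y$ and $g_{m-2}$ on $\partial_1Y$. By
Lemma~\ref{lem-P.C} and the compactness of $Y$ we can fix $L\geq1$ such that
$L^2g_Y$ is admissible and $L^2g_X^\ve$ is admissible for all $0<\ve\leq1$.
Note that $g_X$, $g_Y$, and $L$ are independent of $\ve$.

(3) Suppose $0<\ve\leq1/(2L)$ and put $\delta:=L\ve$. We give $X$ the metric
$L^2g_X^\ve$. To each component of $\partial X$ we attach the following four
pieces, one after the other:
\begin{enumerate}
\item[(a)] the neck of Proposition~\ref{pro-M.N}, with its metric multiplied
by $L^2$;
\item[(b)] the product $Y\times\BT$ with the metric
$L^2g_Y+\delta^2d\beta^2$;
\item[(c)] the funnel of Proposition~\ref{pro-M.F}, starting with its wide
end;
\item[(d)] the cap of Proposition~\ref{pro-M.C}.
\end{enumerate}
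All these metrics are admissible and cylindrical. Along the four
hypersurfaces where consecutive pieces meet, the boundary values from both
sides agree. In order, they are
\begin{gather*}
L^2(\ve^2d\alpha^2+d\beta^2+g_{m-3}),\qquad
L^2(d\alpha^2+\ve^2d\beta^2+g_{m-3}),\\
\delta^2d\beta^2+L^2g_{m-2},\qquad
\delta^2d\beta^2+g_{m-2}.
\end{gather*}
The pieces (a) and (c) are cylinders. Thus, by step~(1), the union is
diffeomorphic to $M$. We obtain an admissible metric $g(\ve)$ on $M$.

(4) By Lemma~\ref{lem-P.C} and Propositions
\ref{pro-M.C}--\ref{pro-M.N},
\begin{align*}
\vol\bigl(M,g(\ve)\bigr)\leq{}&\ve L^m\vol(X,g_X)
 +k\,c(m)L^m\ve\bigl(1+|\log\ve|\bigr)\\
&+2\pi k\,\ve L^m\vol(Y,g_Y)+k\,c(m,L)\,L\ve+k\,V(L\ve).
\end{align*}
The first four terms tend to zero as $\ve\to0$. The upper limit of the last
one is at most $2k\Lambda\sigma_{m-2}$. This proves the theorem.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm-I.B}]
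(1) Let $\{p_j,p_j'\}$, $1\leq j\leq k$, be the pairs of fixed points. At
each of them the generating vector field has a nondegenerate zero whose
linearization is complex linear for a suitable complex structure. So each
zero has index $1$, and $\chi(M)=2k$ by the Poincar\'e--Hopf theorem.

We choose an invariant metric and scale it so that the exponential maps at
the fixed points embed the balls of radius $2$ with disjoint images. Let
$A_j\colon T_{p_j}M\to T_{p_j'}M$ be equivariant orientation reversing
isomorphisms. Replacing $A_j$ by $A_j(A_j^*A_j)^{-1/2}$, we can assume that
they are isometries. Then
\[
i_j:=\exp_{p_j},\qquad i_j':=\exp_{p_j'}\circ A_j
\]
are equivariant embeddings of the closed unit ball of $T_{p_j}M$. The first
one preserves the orientation and the second one reverses it.

(2) Let $N$ be obtained from $M$ by deleting the fixed points and identifying
\[
i_j(tu)\quad\text{with}\quad i_j'\bigl((1-t)u\bigr),\qquad
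|u|=1,\quad0<t<1,\quad1\leq j\leq k.
\]
This is a closed connected oriented manifold. The identifications are
equivariant, so the action descends to $N$. It has no fixed points there.

(3) Now we disregard the action. As $M$ is connected, the disk theorem
provides an isotopy of $M$ which moves the $k$ pairs $(i_j,i_j')$ into
standard position in $k$ disjoint coordinate balls. Since the two embeddings
of each pair have opposite orientations, it follows that $N$ is diffeomorphic
to
\[
M\,\#\,k(\BS^1\times\BS^{m-1}).
\]
In each summand $\BS^1\times\BS^{m-1}$ we take the framed circle
$\BS^1\times\BB^{m-1}$ given by a hemisphere of $\BS^{m-1}$, the connected
sum being formed away from it. Surgery along this circle turns the summand
into
\[
(\BB^2\times\BS^{m-2})\cup(\BS^1\times\BB^{m-1})
=\partial(\BB^2\times\BB^{m-1}),
\]
that is, into the standard sphere $\BS^m$. Hence $M$ is obtained from $N$ by
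surgery along $k$ disjoint framed circles. Theorem~\ref{thm-I.S} gives
\[
\MinVol(M)\leq2k\Lambda\sigma_{m-2}=\Lambda\chi(M)\sigma_{m-2}.\qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm-I.P}]
Since $\chi(\CP^n)=n+1$, the inequality follows from
Example~\ref{exa-I}(c) and Theorem~\ref{thm-I.B}. By \eqref{N.s} and
\eqref{I.q},
\begin{equation}\label{S.q}
\frac{\Lambda(n+1)\sigma_{2n-2}}{v_n}
=\frac{\Lambda}{2\pi}\,\frac{(n+1)\,n!\,(n-1)!}{(2n-2)!}=q_n .
\end{equation}
We have $q_5=3(1+\sqrt2)/14<1$ and $q_{n+1}/q_n=(n+2)/(4n-2)<1$ for $n\geq2$.
Thus $q_n<1$ for $n\geq5$. Finally, Stirling's formula gives
$\binom{2n-2}{n-1}\sim4^{n-1}/\sqrt{\pi n}$, whence the last assertion.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm-I.K}]
Example~\ref{exa-I}(d), Theorem~\ref{thm-I.B}, formula \eqref{S.q}, and
Lemma~\ref{lem-B.K} imply
\[
\MinVol(M)\leq\Lambda\chi(M)\sigma_{2n-2}
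=q_n\,\frac{\chi(M)}{n+1}\,v_n\leq q_n\vol(M,g).\qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor-I}]
Let $m\geq2$ be the dimension of $M$. By Example~\ref{exa-I}(e) and
Theorem~\ref{thm-I.B},
\[
\MinVol(M^r)\leq\Lambda\chi(M)^r\sigma_{rm-2},\qquad r\geq2 .
\]
From \eqref{N.s} we get $\sigma_{2n}\leq2(4\pi)^n/n!$. Hence
$\sigma_{rm-2}^{1/r}\to0$ as $r\to\infty$.
\end{proof}

\end{document}
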